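\documentclass{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dvol}{d\mathrm{vol}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Stability of the Horowitz--Myers geon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a sequence of uniformly asymptotically locally hyperbolic manifolds of dimension $3\le n\le 7$, with toroidal infinity and scalar curvature at least $-n(n-1)$, which satisfy the topological hypothesis of the Brendle--Hung positive energy theorem. We show that if their masses tend to the mass of the Horowitz--Myers geon, then after removing regions of vanishing boundary area they embed almost isometrically in the geon and converge to it in the pointed measured Gromov--Hausdorff sense. No symmetry and no further geometric bounds are assumed in the interior. A corresponding statement holds for fill-ins of flat tori with almost maximal boundary mean curvature.
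\end{abstract}

\maketitle

\section{Introduction}

Fix $3\le n\le7$ and a flat torus $T'$ of dimension $n-2$, and give $T=(\R/\frac{4\pi}{n}\mathbb Z)\times T'$ the product metric $\gamma=d\xi^2+|d\theta|^2$. A complete, connected, oriented Riemannian $n$-manifold $(M,g)$ is \emph{asymptotically locally hyperbolic} with infinity $T$ if the complement of a bounded open set is identified with $[r_0,\infty)\times T$ in such a way that
\begin{equation}\label{eq:ALH}
 g=b+O_4(r^{-n}),\qquad b=r^{-2}dr^2+r^2\gamma .
\end{equation}
Here $O_k$ bounds a tensor and its first $k$ covariant derivatives with respect to $b$. A sequence of such manifolds is \emph{uniformly} asymptotically locally hyperbolic if $r_0$ and the implied constant in \eqref{eq:ALH} do not depend on the index. We call $(M,g)$ \emph{admissible} if it satisfies \eqref{eq:ALH}, its scalar curvature obeys $R\ge-n(n-1)$, and the projection $\theta$ extends from the end to a smooth map $M\to T'$.

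Let $T_\tau=\{r=\tau\}$, let $M_\tau$ be the compact region that it bounds, and let $H$ be its outward mean curvature. The \emph{mass} of an admissible manifold is, up to normalization,
\begin{equation}\label{eq:mass}
 m(g)=\lim_{\tau\to\infty}m_g(\tau),\qquad m_g(\tau)=2\int_{T_\tau}r\,(n-1-H)\,dA .
\end{equation}
If $g=b+r^{2-n}\mathbf m+o_1(r^{-n})$ for a tensor $\mathbf m$ on $T$, this is the familiar integral $\int_Tn\tr_\gamma\mathbf m$. The \emph{Horowitz--Myers geon} $(M_0,g_0)$, a static slice of the AdS soliton, is the manifold $\R^2\times T'$ with metric
\begin{equation}\label{eq:geon}
 g_0=\alpha(r)^{-2}dr^2+\alpha(r)^2d\xi^2+r^2|d\theta|^2,\qquad \alpha(r)^2=r^2-r^{2-n},\qquad r\ge1 .
\end{equation}
It is admissible and has mass $-|T|$. Motivated by the AdS/CFT correspondence, Horowitz and Myers \cite{HM98} conjectured that it is the ground state for these boundary conditions, that is,
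\begin{equation}\label{eq:HM}
 m(g)\ge-|T|,
\end{equation}
with equality only for the geon.

The conjecture was tested perturbatively in \cite{HM98,CM99} and verified for multiply warped products in \cite{BCH+20}. Uniqueness of the geon among static metrics was obtained in \cite{GSW03} under a convexity condition at infinity, and minimizers were shown to be static in \cite{Woo17}. Brendle and Hung proved the inequality \eqref{eq:HM} by minimal slicing \cite{BH24}, and later settled the case of equality \cite{BH25}. This leaves the question of stability: must a manifold of almost minimal mass be close to the geon?

For asymptotically flat manifolds, \cite{HI01} proposed that small mass should force Gromov--Hausdorff closeness to Euclidean space once a region of small boundary area is discarded. This was proved by \cite{DS25} in dimension three using harmonic functions, and recently by \cite{WZ26} in all dimensions using minimal graphs. Less is known with a negative cosmological constant. There are results outside a compact set \cite{DGS14}, in spherical symmetry \cite{SS17}, and for graphs \cite{CGP23,AL25}. In each of these works the model has constant curvature. We are not aware of a nonperturbative stability result for the geon, and the purpose of this article is to prove one.

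\begin{theorem}\label{thm:main}
Let $(M_i,g_i)$ be a uniformly asymptotically locally hyperbolic sequence of admissible manifolds with $m(g_i)\to-|T|$. Then for large $i$ there are bounded open sets $Z_i\subset M_i$ and smooth embeddings $U_i$ of a neighborhood of $M_i\setminus Z_i$ into $M_0$ with the following properties.
\begin{enumerate}
\item The area $|\partial Z_i|$, taken in the sense of Hausdorff measure, tends to zero.
\item $\sup_{M_i\setminus Z_i}|U_i^*g_0-g_i|_{g_i}\to0$ and $\Vol\big(M_0\setminus U_i(M_i\setminus Z_i)\big)\to0$.
\item If $d_i$ is the induced length metric of $M_i\setminus Z_i$, then $\sup_{x,y}|d_i(x,y)-d_{g_0}(U_ix,U_iy)|\to0$.
\end{enumerate}
In particular, for any base points whose images converge, $(M_i\setminus Z_i,d_i)$ converges to the geon in the pointed measured Gromov--Hausdorff sense.
\end{theorem}

\begin{remark}
The excision is necessary. After perturbing $g_0$ slightly so that $R>-n(n-1)$ near a point, one may attach a round sphere of any size through a Gromov--Lawson neck without changing the mass further.
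\end{remark}

\begin{remark}
Uniformity concerns only the end. Volume, diameter, Ricci curvature and isoperimetric constants are unrestricted in the interior. In the asymptotically flat theorems of \cite{DS25,WZ26} no uniformity is needed, and we do not know whether it can be dropped here. Our argument gives no rate of convergence.
\end{remark}

There is also a quasi-local version, which involves no asymptotic hypothesis. Fix $r_*>1$, let $\Omega_0=\{r\le r_*\}\subset M_0$, and let $H_*$ be the mean curvature of $\partial\Omega_0$. Every Riemannian product of a circle and a flat $(n-2)$-torus arises as $\partial\Omega_0$ for suitable $r_*$ and $T'$. An \emph{admissible fill-in} is a compact, connected, oriented manifold $(\Omega,g)$ with $R\ge-n(n-1)$, whose boundary is isometrically identified with $\partial\Omega_0$ so that $\theta$ extends to $\Omega$. Upper bounds for the mean curvature of such fill-ins were established in \cite{BH24,Wan24}.

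\begin{theorem}\label{thm:fill}
Let $(\Omega_i,g_i)$ be admissible fill-ins with $\liminf_i\min_{\partial\Omega_i}H\ge H_*$. Then for large $i$ there are relatively open sets $Z_i\subset\Omega_i$, whose relative boundaries have area tending to zero, and embeddings $U_i:\Omega_i\setminus Z_i\to M_0$ such that
\[
 \sup|U_i^*g_0-g_i|_{g_i}\to0,\qquad \Vol\big(U_i(\Omega_i\setminus Z_i)\,\triangle\,\Omega_0\big)\to0 .
\]
\end{theorem}

The proofs use the inequality of \cite{BH24} but not the rigidity theorem. As in \cite{WZ26}, Hessian bounds come from applying the mass inequality to conformal changes of graph metrics. Here the graphs lie in a warped product, and they only produce the $n-2$ torus coordinates. The two remaining coordinates are recovered from a weak form of the static equation and a Rellich identity.

\section{Conformal reduction and a mass-energy inequality}\label{sec:energy}

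In this section we show that the \emph{deficit} $\delta=m(g)+|T|$ of an admissible manifold controls an energy associated with any deformation of the metric. Throughout the paper,
\[
 q=n-\tfrac14,\qquad S=R+n(n-1),
\]
and constants depend on $(M,g)$ only through the constants in \eqref{eq:ALH} unless we say otherwise.

\subsection{The mass and the potential}

For a foliation by hypersurfaces $\Sigma$ with lapse $\mathsf N$, unit normal $\nu$ and second fundamental form $A$, the Gauss and Riccati equations give
\begin{equation}\label{eq:fol}
 R=R_\Sigma-2\mathsf N^{-1}\Delta_\Sigma\mathsf N-2\nu(H)-H^2-|A|^2 .
\end{equation}
Apply this to the tori $T_\tau$, whose total scalar curvature is quadratic in $g-b$. The result is
\begin{equation}\label{eq:massflux}
 m_g(\tau')-m_g(\tau)=\int_{\{\tau<r<\tau'\}}rS\,\dvol+O(\tau^{-n}).
\end{equation}
Since $m_g(\tau)$ is bounded and $S\ge0$, the limit \eqref{eq:mass} exists. Our main external input is the following.

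\begin{theorem}[Systolic inequality, {\cite[Theorem 1.3]{BH24}}]\label{thm:BH}
Let $\Omega$ be a compact, connected, orientable manifold of dimension $3\le n\le7$ with $R\ge-n(n-1)$. Let $\theta_0:\partial\Omega\to S^1$ and $\theta:\Omega\to T^{n-2}$ be smooth maps such that $(\theta_0,\theta)$ has nonzero degree on $\partial\Omega$. If $\sigma$ is the least length of a closed curve in $\partial\Omega$ on which $\theta_0$ has nonzero degree, then
\[
 2\sigma^n\inf_{\partial\Omega}\big(H-(n-1)\big)<(4\pi/n)^n .
\]
\end{theorem}

We need the resulting mass inequality with slower decay and an inner boundary.

\begin{lemma}\label{lem:BH}
Let $(\hat M,\hat g)$ be as in the definition of admissibility, with two changes. It may have a compact minimal boundary, and its end need only satisfy $\hat g=r^{-2}dr^2+r^2\hat\gamma+O_2(r^{-q})$, where $\hat\gamma=\gamma+(a\cdot d\theta)^2$ for some $a\in\R^{n-2}$. Then $\liminf_{\tau\to\infty}m_{\hat g}(\tau)\ge-\sqrt{1+|a|^2}\,|T|$.
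\end{lemma}

\begin{proof}
Let $\bar H$ be the average of $H$ over $T_\tau$ with respect to the flat metric $\tau^2\hat\gamma$, and solve $\Delta w=H-\bar H$ in that metric with $w$ of mean zero. Elliptic estimates give $w=O(\tau^{2-q})$ and $|\nabla w|+|\nabla^2w|=O(\tau^{1-q})$. The torus $\{r=\tau e^w\}$ has mean curvature
\[
 H-\Delta w+O\big(|w||\Delta w|+|\nabla w|^2+\tau^{-q}\|w\|_{C^2}\big)=\bar H+O(\tau^{2-2q})=\bar H+o(\tau^{-n}),
\]
and for $\theta_0=\xi$ it has $\sigma=(1+o(1))4\pi\tau/n$. Theorem \ref{thm:BH} gives $2\tau^n(\bar H-n+1)\le1+o(1)$, which is the claim.

If there is a minimal boundary, first scale the enclosed region by a factor slightly larger than one, so that the scalar curvature inequality is strict. By \cite{B\"aH23}, its double along the minimal boundary can be smoothed near the seam while preserving this inequality. Apply Theorem \ref{thm:BH} to the double, with $\theta_0$ constant on the second torus, and let the factor tend to one.
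\end{proof}

\begin{lemma}[The potential]\label{lem:V}
There is a function $V>0$ with $\Delta V=nV$, such that $V=r\,(1+O_4(r^{-n}))$ on the end and $V\le C$ elsewhere.
\end{lemma}

\begin{proof}
Let $\hat r>0$ equal $r$ for large $r$ and be constant off the end. Then $|\Delta\hat r-n\hat r|\le C\hat r^{1-n}$. The solution on $M_\tau$ with boundary value $\tau$ is positive and differs from $\hat r$ by at most $C$, by the maximum principle. The barrier $r^{1-n}$ improves this to $Cr^{1-n}$. Now let $\tau\to\infty$ and use Schauder estimates.
\end{proof}

We shall write
\[
 v=\log V,\qquad p=\nabla v,\qquad d\mu=V\dvol,\qquad \Div_VX=V^{-1}\Div(VX),
\]
so that $\Div_Vp=n$. The divergence theorem and the co-area formula give $\mu(v\le t)\le C(t)$ and
\begin{equation}\label{eq:flux}
 \int_{\{t_1<v<t_2\}}|p|^2d\mu=n\int_{t_1}^{t_2}\mu(v\le t)\,dt .
\end{equation}

\subsection{Mass-energy inequality}

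A \emph{deformation} of $g$ is a smooth metric $\bar g$ on $M$ which, outside a compact set, has the form $g+V^2du^2$ with $u=a\cdot\theta+O_4(r^{-q-1})$ and $a\in\R^{n-2}$. Let $W=\dvol_{\bar g}/\dvol_g$ and $\Xi=\bar\nabla\log W+p-\bar\nabla v$. Then
\begin{equation}\label{eq:Xi}
 \bar\Delta\varphi=\Div_V\bar\nabla\varphi+\la\Xi-p,\nabla\varphi\ra .
\end{equation}

\begin{proposition}\label{prop:energy}
Let $\bar g$ be a deformation with $\bar R=R+G-2\Div_V(\Xi-J)$, where $J=0$ and $G\ge0$ outside a compact set. Define
\[
 \mathcal E(\varphi)=\int_M\big(4|d\varphi|_{\bar g}^2+G\varphi^2-2J(\varphi^2)\big)\,d\mu ,
\]
and suppose that $\mathcal E(\varphi)\ge-n\int\varphi^2d\mu$ for all compactly supported $\varphi$. Then there is a positive function $\phi=1+O_2(r^{-q})$ such that
\[
 \mathcal E(\phi)+\int_M\big(2n(\phi-1)^2+S\phi^2\big)\,d\mu\le\delta .
\]
\end{proposition}

\begin{proof}
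In this proof implied constants may depend on $\bar g$. Let $\mathcal L=-4\bar\Delta+\bar S+4n$. By \eqref{eq:Xi} and $\Div_Vp=n$, every function $\varphi$ satisfies
\begin{equation}\label{eq:identity}
 \varphi\mathcal L\varphi=4|d\varphi|^2_{\bar g}+(S+G+2n)\varphi^2-2J(\varphi^2)-2\Div_V\big(\bar\nabla\varphi^2+\varphi^2(\Xi-J-p)\big).
\end{equation}
Take $\varphi$ to be the first Dirichlet eigenfunction on $M_\tau$ and integrate against $\mu$. This shows that the spectrum of $\mathcal L$ on $L^2(\bar g)$ lies in $[n,\infty)$. Since $\bar S=O_1(r^{-q})$ is square integrable, there is a solution of $\mathcal L\phi=4n$ with $\phi-1\in L^2$. Elliptic estimates and the barrier $r^{-q}$ give $\phi-1=O_2(r^{-q})$. Testing against the negative part of $\phi$ and using the strong maximum principle, we find $\phi>0$. The metric $\hat g=\phi^{4/(n-1)}\bar g$ then satisfies
\begin{equation}\label{eq:conf}
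 \phi^{\frac4{n-1}}\hat R\ge\bar R-4\phi^{-1}\bar\Delta\phi=-n(n-1)-4n(1-\phi^{-1})\ge-n(n-1)\phi^{\frac4{n-1}},
\end{equation}
so Lemma \ref{lem:BH} applies to it.

Next integrate \eqref{eq:identity} over $M_\tau$ with $\varphi=\phi$, and write $2n\phi^2-4n\phi=2n(\phi-1)^2-2\Div_Vp$. The quantity to be estimated, taken over $M_\tau$, equals
\begin{equation}\label{eq:bdry}
 2\int_{T_\tau}V\big\la\bar\nabla\phi^2-(\phi^2-1)p+\phi^2\Xi,\nu\big\ra\,dA
 =2\int_{T_\tau}r\big(2\nu(\phi)-2(\phi-1)+\nu(\log W)\big)\,dA+o(1).
\end{equation}
On the end put $X=V\nabla u/W$. Then $\la X,\nu\ra$ and $\Div X$ are $O(r^{-q})$, and the $\bar g$-unit normal of $T_\tau$ is $\bar\nu=\nu-\la X,\nu\ra X+O_1(r^{-2q})$. From $\bar H=W^{-1}\Div(W\bar\nu)$ and the conformal change we obtain
\[
 \hat H-H=\nu(\log W)-X\la X,\nu\ra+2\nu(\phi)-2(\phi-1)+O(r^{-2q}).
\]
Up to $O(r^{-q})$, the field $X$ is tangent to and parallel along the flat tori. Hence the second term integrates to a negligible error, and \eqref{eq:bdry} equals $m_g(\tau)-(1+|a|^2)^{-1/2}m_{\hat g}(\tau)+o(1)$. By Lemma \ref{lem:BH} this is at most $\delta+o(1)$.
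\end{proof}

\subsection{Weighted Cheeger inequality}

The potential could be tiny on a region of enormous volume which absorbs a definite part of its flux. The next result excludes this when the deficit is small.

\begin{proposition}\label{prop:cheeger}
Every bounded smooth domain $E\subset M$ satisfies $\mu(E)\le\int_{\partial E}V\,dA+\delta$. Consequently,
\begin{equation}\label{eq:nosink}
 \mu(V\le\eps)\le\delta+C|\log\eps|^{-1/2}\qquad\text{for }0<\eps<1 .
\end{equation}
\end{proposition}

\begin{proof}
Minimize $\int_{\partial E}V\,dA-\mu(E)$ among bounded sets of finite perimeter. Since $\Div_V(p/|p|)>1$ far out in the end, intersecting with a fixed sublevel set of $V$ does not increase the functional, and a minimizer $E$ exists. It suffices to show $\mu(E)\le\delta$. As $n\le7$, the boundary $\Sigma=\partial E$ is smooth, with $H+\la p,\nu\ra=1$ for the normal pointing out of $E$. The complement $M'$ of $E$ is connected, because filling in a bounded component would lower the functional. Comparing $E$ with $\emptyset$ and with the sets $E\cup\{\varphi>t\}$ gives
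\begin{equation}\label{eq:trace}
 \int_\Sigma V\,dA\le\mu(E),\qquad\int_\Sigma V\varphi\,dA\le\int_{M'}|\nabla\varphi|\,d\mu
\end{equation}
for all $\varphi\ge0$ tending to zero at infinity. If $\varphi=\sqrt V\psi$ has bounded support, integration by parts and \eqref{eq:trace} yield
\begin{align*}
 \int_{M'}(|\nabla\varphi|^2+n\varphi^2)\,\dvol-\frac12\int_\Sigma H\varphi^2dA
 &=\int_{M'}\Big(|\nabla\psi|^2+\big(\tfrac n2+\tfrac14|p|^2\big)\psi^2\Big)d\mu-\frac12\int_\Sigma V\psi^2dA\\
 &\ge\int_{M'}\varphi^2\dvol .
\end{align*}
As in the previous proof, there is therefore a positive function $\phi=1+O_2(r^{-q})$ on $M'$ with $\Delta\phi=n(\phi-1)$ and $2\nu(\phi)+H\phi=0$ on $\Sigma$. The metric $\phi^{4/(n-1)}g$ has minimal boundary, and its scalar curvature is at least $-n(n-1)$ by the computation \eqref{eq:conf}. Integrate the identity
\[
 4|\nabla\phi|^2+2n(\phi-1)^2=2\Div_V\big(\nabla\phi^2-(\phi^2-1)p\big)
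\]
over $M'$ and estimate the flux at infinity as in \eqref{eq:bdry}. We find
\[
 \delta\ge\int_{M'}\big(4|\nabla\phi|^2+2n(\phi-1)^2\big)d\mu+2n\mu(E)-2\int_\Sigma V\phi^2dA .
\]
By \eqref{eq:trace}, $2\int_\Sigma V\phi^2\le4\mu(E)+8\int_{M'}|\phi-1||\nabla\phi|\,d\mu$. Thus $\delta\ge(2n-4)\mu(E)$.

For \eqref{eq:nosink}, apply the inequality to $\{v\le t\}$ and average over $\log\eps<t<0$. The average of the boundary term is $|\log\eps|^{-1}\int_{\{\eps<V<1\}}|p|\,d\mu$, which is at most $C|\log\eps|^{-1/2}$ by \eqref{eq:flux}.
\end{proof}

\section{Hessian estimates via warped graphs}\label{sec:graphs}

We now apply Proposition \ref{prop:energy} to graphs in $(M\times\R,\,g+V^2dt^2)$. The estimates are expressed through the operator on vector fields
\[
 DX(\,\cdot\,)=\nabla_{(\cdot)}X+\la X,\cdot\,\ra\,p .
\]
It satisfies $\tr DX=\Div_VX$ and $Dp=V^{-1}\nabla^2V$, and for a symmetric tensor $h$ we have
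\begin{equation}\label{eq:adj}
 \Div_V\big(h(X)\big)=\la\Div h,X\ra+\la h,DX\ra .
\end{equation}
The tensor $D(V\nabla f)$ is the one in the static Reilly formula of \cite{LX19}. It vanishes exactly when $V^2\nabla f$ is a Killing field.

\subsection{The graph deformation}

Let $u=a\cdot\theta+w$, where $|a|\le1$ and $w$ is a function on $M$. Although $u$ is multivalued, the following objects are globally defined:
\[
 \bar g=g+V^2du^2,\qquad W=\sqrt{1+V^2|du|^2},\qquad X=V\nabla u/W .
\]
The next lemma is proved in Appendix \ref{app:graphs}.

\begin{lemma}[Existence of graphs]\label{lem:graphs}
Let $H_0(x,t)$ be smooth and bounded, with $tH_0\ge0$ for large $|t|$ and $H_0=0$ for $x$ outside some $M_\tau$. Then
\begin{equation}\label{eq:graph}
 \Div_VX=H_0(x,w)/W
\end{equation}
has a smooth solution with $w=O_4(r^{-q-1})$ on $\{r\ge r_1\}$. The radius $r_1$ and the implied constant depend only on $\tau$ and the constants in \eqref{eq:ALH}.
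\end{lemma}

\begin{proposition}\label{prop:hess}
If $u$ is such a solution and $|H_0|\le\frac12$, then there is a function $\phi>0$ with
\[
 \int_M\Big(|d\phi|_{\bar g}^2+(\phi-1)^2+\phi^2\frac{|DX|^2}{W^2}\Big)d\mu\le\delta+6\int_MH_0^2\,d\mu .
\]
\end{proposition}

\begin{proof}
Write $\mathcal H=\Div_VX$. We use a form of the generalized Schoen--Yau identity of \cite{BK10}, namely
\begin{equation}\label{eq:SY}
 \bar R=R+Q-\mathcal H^2-2\Div_V(\Xi-\mathcal HX),\qquad Q=\tr(DX\circ DX)\ge|DX|^2/W^2 .
\end{equation}
It is trivial in the interior of $\{X=0\}$, so by continuity it suffices to check it where $X=\beta\nu$ with $\beta>0$ and $|\nu|=1$. The level sets of $u$ have lapse $\mathsf N=V/(W\beta)$, and passing to $\bar g$ multiplies the lapse by $W$. Put $\omega=\nabla_\Sigma\log W=W^2\beta\nabla_\Sigma\beta$ and $k=\nu(\beta)+\beta\la p,\nu\ra$. Then $\mathcal H=\beta H+k$ and $\Xi=\omega+kX$, and \eqref{eq:fol} gives
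\begin{align*}
 \bar R-R&=-2W^{-1}\Delta_\Sigma W-4\la\omega,\nabla\log\mathsf N\ra+2\beta\,\nu(\beta H)+\beta^2(H^2+|A|^2)\\
 &=-2\Div_V(\omega-\beta HX)+\beta^2|A|^2+k^2+2W^2|\nabla_\Sigma\beta|^2-\mathcal H^2 .
\end{align*}
The components of $DX$ are $\beta A$, $k$, and the off-diagonal blocks $\nabla_\Sigma\beta$ and $W^2\nabla_\Sigma\beta$. This proves \eqref{eq:SY}.

Now take $G=Q-\mathcal H^2$ and $J=\mathcal HX$. Since $|X(\varphi)|\le W|d\varphi|_{\bar g}$, equation \eqref{eq:graph} implies
\[
 \mathcal E(\varphi)\ge\int_M\big(2|d\varphi|_{\bar g}^2+Q\varphi^2-3H_0^2\varphi^2\big)d\mu .
\]
Proposition \ref{prop:energy} applies, and the result follows from $3H_0^2\phi^2\le6H_0^2+\frac32(\phi-1)^2$.
\end{proof}

\subsection{The limit along the end}

From here until Section \ref{sec:proofs} we work with a sequence as in Theorem \ref{thm:main}. We omit the index $i$ and pass to subsequences freely. For rational $a$ with $|a|\le1$, let $u^a$ solve \eqref{eq:graph} with $H_0=0$. We may assume that $g$, $V$ and each $u^a$ converge in $C^{3,1/2}_{\rm loc}$ on a fixed neighborhood of infinity, to limits $g_\infty$, $V_\infty$ and $u^a_\infty$ with the same asymptotics.

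\begin{lemma}\label{lem:end}
We have $m(g_\infty)=-|T|$. Near infinity, $u_\infty^a=a\cdot\theta_\infty$ for a map $\theta_\infty$ into $T'$, and the fields $V_\infty\nabla\theta_\infty^j$ are orthonormal, orthogonal to $p$, and annihilated by $D$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:energy} with $\bar g=g$. Since $S$ is bounded on the end, its $\mu$-integral there is at most $C\delta$. The first claim follows from \eqref{eq:massflux}.

By Proposition \ref{prop:hess}, the limiting fields $X^a$ satisfy $DX^a=0$. Any solution of $DX=0$ has $|\nabla X|\le|p||X|$, and $|p|\to1$ at infinity, so a solution which is $O(r^{-q})$ vanishes. Comparing asymptotics, we see that $E^a=\sqrt{1+|a|^2}\,X^a$ is linear in $a$. Moreover $\nabla|E^a|^2=-2\la E^a,p\ra E^a$, so $|E^a|$ is constant along curves orthogonal to $E^a$. Every point near infinity lies on such a curve running to infinity. Hence $|E^a|=|a|$ and $\la E^a,p\ra=0$. It follows that $W=\sqrt{1+|a|^2}$ and $E^a=V_\infty\nabla u^a_\infty$.
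\end{proof}

Choose rational numbers $s=s_i\to0$ so slowly that $\delta/s^2\to0$ and that the map $\tilde\theta:M\to T'$ with components $\tilde\theta^j=s^{-1}u^{s\mathbf e_j}$ converges to $\theta_\infty$ in $C^2_{\rm loc}$ near infinity. Here $\mathbf e_j$ is the standard basis of $\R^{n-2}$. Set
\[
 E_j=V\nabla\tilde\theta^j,\qquad K=|\log s| .
\]

\subsection{Cutoffs}

Fix any $\rho$ so large that the preceding statements hold on $\{V\ge\rho/4\}$. Let $N=\{V\le\rho\}$ and $N_\eps=\{\eps\le V\le\rho\}$, and call $N_{\rho/2}$ the \emph{collar}. The symbol $o(1)$ refers to $i\to\infty$ with all other parameters fixed. Constants may depend on $\rho$, $\eps$ and fixed auxiliary functions, but not on $i$. Convergence in measure is taken on $N$ with respect to $\mu$; by \eqref{eq:nosink} it can be checked on each $N_\eps$.

A sequence of tensor fields is \emph{null} if it tends to zero in $L^2(N_\eps)$ for every $\eps$. It is \emph{tame} if it consists of Lipschitz fields and is bounded in $L^\infty(N_\eps)\cap H^1(N_\eps)$ for every $\eps$. By \eqref{eq:flux}, $V$ is tame. A \emph{cutoff} is a sequence of Lipschitz functions $0\le\chi\le1$ such that $1-\chi$ and $\nabla\chi$ are null, and its \emph{good set} is $\{\chi>0\}$.

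Products of cutoffs are cutoffs, and so is $(2\chi-1)_+$. We therefore keep a single cutoff $\chi$ and shrink its good set when convenient. We write $A\approx B$ if $(A-B)1_{\{\chi>0\}}$ is null. A sequence of vector fields $Y$ is \emph{regular} if $DY\,1_{\{\chi>0\}}$ is bounded in each $L^2(N_\eps)$.

Let $\kappa_L(t)$ equal $1$ for $t\le L$, equal $0$ for $t\ge L^2$, and be linear in $\log t$ in between. Since $|\nabla Y|\le|DY|+|p||Y|$,
\begin{equation}\label{eq:log}
 |\nabla\kappa_L(|Y|)|\le\frac1{\log L}\Big(\frac{|DY|}{|Y|}+|p|\Big)1_{\{L\le|Y|\le L^2\}} .
\end{equation}
For the same reason, if $Y$ is regular then $\chi$ times a compactly supported Lipschitz expression in $Y$ is tame.

We record three facts. First, a tame sequence which is null on the collar has traces tending to zero in $L^2(\partial N)$, because the geometry of the collar is uniformly bounded. Second,
\begin{equation}\label{eq:cacc}
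 \int_{N_\eps}\varphi^2|p|^2d\mu\le C\int_{N_{\eps/2}}(\varphi^2+|\nabla\varphi|^2)\,d\mu .
\end{equation}
To see this, test $\Delta V\ge0$ against $\varphi^2(V-\eps/2)_+$ times the square of a function that cuts off within the collar, where $p$ is bounded. Third, let $\eta=\eta(v)$ be smooth and nondecreasing, equal to $0$ for $V\le\eps$ and to $1$ for $V\ge2\eps$. If the trace of $\varphi$ tends to zero in $L^1(\partial N)$, integrating $\Div_V(\eta\varphi p)$ gives the \emph{transport identity}
\begin{equation}\label{eq:T}
 \int_N\varphi\,\big(n\eta+\eta'|p|^2\big)\,d\mu=-\int_N\eta\,\la\nabla\varphi,p\ra\,d\mu+o(1).
\end{equation}
This identity carries information inward from the end, and replaces a Poincar\'e inequality. The letter $\eta$ will always denote a function of this kind.

\begin{lemma}\label{lem:E}
There is a cutoff for which $DE_j\approx0$ for all $j$.
\end{lemma}

\begin{proof}
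Let $X$ and $\phi$ belong to $u^{s\mathbf e_j}$, put $Y=X/s$, and set
\begin{equation}\label{eq:chi}
 \chi=\min\{1,(4\phi-2)_+\}\cdot\kappa_{s^{-1/4}}(|Y|).
\end{equation}
On $\{\chi>0\}$ we have $\phi>\frac12$ and $|Y|\le s^{-1/2}$. There $W=1+O(s)$ and
\begin{equation}\label{eq:WY}
 |D(WY)-DY|\le Cs|DY|+Cs^{1/2}|p| .
\end{equation}
By Proposition \ref{prop:hess} and $\delta/s^2\to0$, both $\nabla\phi$ and $DY$ tend to zero in $L^2(\{\chi>0\})$. Hence $\nabla\chi$ is null by \eqref{eq:log}. The function $1-\chi$ is null on the collar, so it is null by \eqref{eq:T}. Since $E_j=WY$, the lemma follows from \eqref{eq:WY}.
\end{proof}

\subsection{Regularization}

Solutions of linear equations need not have controlled Hessians, because thin handles act on them as point sources. The flux in \eqref{eq:graph} is bounded, and we use this equation to replace them by better functions.

\begin{lemma}\label{lem:reg}
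Let $f$ be smooth and supported in $\{V\le2\rho\}$, with $|f|\le K$. Put $Z=V\nabla f$, and suppose that $\Div_VZ=F+F'$, where $F$ is bounded in $L^2(\mu)$ and $F'\to0$ in $L^1(\mu)$. After shrinking the good set, there is a smooth function $\tilde f$ such that $\tilde Z=V\nabla\tilde f$ is regular, $\tilde f\approx f$, and $\tilde Z\approx Z$. Moreover, $\Div_V(\tilde Z-Z)\to0$ in $L^1(N_\eps\cap\{\chi>0\})$ for every $\eps$.
\end{lemma}

\begin{proof}
Moving a small $L^1$ error into $F'$, we may assume that $F$ is smooth and supported in $\{V\le3\rho\}$, with $|F|\le K$. Let $0\le\psi\le1$ be smooth, equal to $1$ on this set, and supported in $\{V\le4\rho\}$. Let $\zeta$ be smooth, odd and nondecreasing, with $\zeta(t)=t$ for $|t|\le\frac12$ and $\zeta(t)=1$ for $t\ge1$. Solve \eqref{eq:graph} with $a=0$ and
\[
 H_0=s\psi\big(F+\sqrt{1+F^2}\,\zeta(t)\big),\qquad t=u/s-f .
\]
Put $\tilde f=u/s$ and $Y=X/s$, so that $\tilde Z=WY$, and define $\chi$ by \eqref{eq:chi}. The right side in Proposition \ref{prop:hess} is $O(s^2)$. Hence on $\{\chi>0\}$ we have $\|DY\|_{L^2(\mu)}\le C$ and $\|\nabla\phi\|_{L^2(\mu)}\le Cs$, and also $\mu(\phi<\frac34)\le Cs^2$.

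Since $uH_0\ge0$ where $|u|\ge s(K+1)$, the maximum principle gives $|u|\le s(K+1)$. Testing the equations for $u$ and $f$ against $u$ and $f$ then yields
\begin{equation}\label{eq:en}
 \int_M(|Y|^2+|Z|^2)\,\dvol\le CK .
\end{equation}
Outside a fixed $M_\tau$, the functions $\pm CKs/V$ are barriers for $u$, and the equation is uniformly elliptic by Lemma \ref{lem:graphs}. Thus $|Y|\le CK$ there. In particular, only the first factor of \eqref{eq:chi} varies outside $M_\tau$, and its gradient has $L^1(\mu)$ norm $O(s^2)$. On $M_\tau$, \eqref{eq:log} and $\int_{M_\tau}|\nabla V|^2\dvol\le C$ give $\|V\nabla\chi\|_{L^2(\dvol)}\le C/K$. Together with \eqref{eq:en}, this shows that $\chi$ is a cutoff and that
\[
 \int_M|\nabla\chi|\,(|Y|+|Z|)\,d\mu\to0 .
\]

Now test the equation for $\Div_V(Y-Z)$ against $\chi^2\zeta(t)$, using $V\nabla t=WY-Z$:
\begin{multline*}
 \int\chi^2\zeta'\la Y-Z,WY-Z\ra\,\dvol+\int\chi^2\psi\sqrt{1+F^2}\,\frac{\zeta^2}W\,d\mu\\
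 =\int\chi^2\zeta\big(F'+F(1-W^{-1})\big)\,d\mu-2\int\chi\zeta\la\nabla\chi,Y-Z\ra\,d\mu\longrightarrow0 .
\end{multline*}
As $W=1+O(s)$ on $\{\chi>0\}$, it follows that $\chi\zeta(t)$ and $\chi\sqrt{\zeta'}(\tilde Z-Z)$ are null. Therefore $(2\chi-1)_+(1-2|\zeta(t)|)_+$ is a cutoff. On its good set $|t|<\frac12$ and $\zeta'=1$. The assertions now follow from \eqref{eq:WY} and the equation.
\end{proof}

\begin{corollary}\label{cor:Y}
There is a regular field $Y$ with $Y\approx p$. Furthermore, $\int_A|p|^2d\mu\to0$ for any sets $A\subset N_\eps$ with $\mu(A)\to0$.
\end{corollary}

\begin{proof}
Let $\psi(t)$ be supported in $[-\log K,\log2\rho]$ and equal to $1$ on $[1-\log K,\log\rho]$, with $0\le\psi\le1$ and $|\psi'|\le C$. Take $f=-\int_v^\infty\psi(t)e^{-t}dt$. Then $|f|\le K$, $Z=\psi p$, and $\Div_VZ=n\psi+\psi'|p|^2$. The part of $\psi'|p|^2$ in $\{v<0\}$ tends to zero in $L^1$ by \eqref{eq:flux} and \eqref{eq:nosink}, and the other terms are bounded. Lemma \ref{lem:reg} provides $Y$.

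Put $\lambda_L=\chi\kappa_L(|Y|)$. By \eqref{eq:log} and \eqref{eq:cacc},
\begin{equation}\label{eq:lambda}
 \|1-\lambda_L\|_{H^1(N_\eps)}+\|(1-\lambda_L)p\|_{L^2(N_\eps)}\le C/\log L+o(1).
\end{equation}
Since $\lambda_L|p|$ is at most $L^2$ plus a null sequence, the second claim follows.
\end{proof}

In particular, a sequence which is bounded by $C(1+|p|)$ and tends to zero in measure is null. From now on $Y$ denotes the field of Corollary \ref{cor:Y}.

\section{Splitting and the static equation}\label{sec:static}

In this section we determine the limiting values of all inner products among $p$ and the $E_j$, and we identify the weak limit of the Hessian of $V$.

\subsection{The torus directions}

A solution of $DE=0$ need not have constant length, as hyperbolic space shows. Constancy has to be propagated from the end.

\begin{proposition}\label{prop:frame}
After shrinking the good set, the $E_j$ are bounded on it, and it carries orthonormal fields $e_1,\dots,e_{n-2}$ with $e_j\approx E_j$, $De_j\approx0$ and $\la e_j,p\ra\approx0$.
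\end{proposition}

\begin{proof}
Let $E=\sum a_jE_j$ with $|a|=1$, and put $y=|E|^2$ and $\ell=\la E,p\ra$. By Lemma \ref{lem:end}, $y\to1$ and $\ell\to0$ on the collar. For a piecewise linear function $\zeta$ which is eventually constant, Lemma \ref{lem:E} gives
\begin{equation}\label{eq:dy}
 \nabla\zeta(y)\approx-2\zeta'(y)\,\ell E .
\end{equation}
For $0\le t\le1$, apply \eqref{eq:T} to $\varphi=\chi\big((1+t-y)_+-t\big)$. This yields
\begin{equation}\label{eq:low}
 \int_N\eta\chi\Big(n(1+t-y)_++2\ell^2\,1_{\{y<1+t\}}\Big)d\mu\le Ct+o(1).
\end{equation}
Taking $t=0$ shows that $(1-y)_+\to0$ in measure.

For the opposite bound let $\zeta_t=\min\{1,(y-1)_+/t\}$, where $0<t<1$. Set $k=\la E,Y\ra$ and $\hat E=\eta\lambda_L\psi(y)E$, where $\psi$ is Lipschitz, compactly supported, and equal to $1/y$ on $[1,2]$. Define
\[
 I_t(k)=-\int_Nk\,\la\nabla\zeta_t,\hat E\ra\,d\mu .
\]
By \eqref{eq:dy}, $I_t(k)=-\int\eta\lambda_L\la\nabla\zeta_t,p\ra\,d\mu+o(1)$. Hence \eqref{eq:T} with $\varphi=\lambda_L\zeta_{t^6}$, together with \eqref{eq:lambda}, gives
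\begin{equation}\label{eq:up}
 n\int_N\eta\lambda_L\zeta_{t^6}\,d\mu\le I_{t^6}(k)+C/\log L+o(1),
\end{equation}
with $C$ independent of $t$ and $L$. Let $k_t=\max\{-t^2,\min\{t^2,k\}\}$, and split
\[
 I_{t^6}(k)=I_t(k_t)+\big(I_{t^6}(k_t)-I_t(k_t)\big)+I_{t^6}(k-k_t).
\]
The fields $k_t\hat E$ and $(k-k_t)\hat E$ are null on the collar and tame, with bounds $C_L$ independent of $t$. We estimate the three terms in turn.

The first is at most $C_Lt+o(1)$ by \eqref{eq:dy}. For the second, we may assume that the distributions of $\min\{y,3\}$ on $(N_\eps,\mu)$ converge weakly to a finite measure $\varpi$. Integration by parts bounds this term by
\[
 C_L\|\zeta_{t^6}-\zeta_t\|_{L^2(N_\eps)}+o(1)\le C_L\,\varpi\big((1,1+t)\big)^{1/2}+o(1).
\]
The third equals $-\int(1-\zeta_{t^6})\Div_V\big((k-k_t)\hat E\big)d\mu+o(1)$. The integrand vanishes almost everywhere outside $N_\eps\cap\{y<1+t^6,\ |k|>t^2\}$. By \eqref{eq:low}, used with a smaller $\eps$, this set has measure at most $Ct^2+o(1)$. So the third term is at most $C_Lt+o(1)$.

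Since $\zeta_{t^6}\ge\min\{1,(y-1)_+\}$, we may let $i\to\infty$, then $t\to0$, and then $L\to\infty$ in \eqref{eq:up}. We conclude that $y\to1$ in measure. By \eqref{eq:low}, also $\ell\to0$ in measure. Corollary \ref{cor:Y} and \eqref{eq:dy} now show that $\chi\zeta(y)$ is a cutoff whenever $0\le\zeta\le1$ has compact support and $\zeta(1)=1$. Using finitely many vectors $a$, we shrink the good set so that the Gram matrix of the $E_j$ is close to the identity on it. This matrix tends to the identity in measure and has null gradient on the good set. Gram--Schmidt produces the $e_j$.
\end{proof}

\subsection{The Hessian of the potential}

On the good set let $\Pi$ be the orthogonal projection onto the $2$-plane normal to the $e_j$, and define
\begin{equation}\label{eq:M}
 \mathcal M=|p|^2(I-\Pi)+\tfrac12\big(n-(n-2)|p|^2\big)\Pi .
\end{equation}

\begin{proposition}\label{prop:static}
If $h$ is a tame symmetric $2$-tensor which vanishes outside $N_\eps\cap\{\chi>0\}$ for some $\eps$, then
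\[
 \int_N\la h,Dp-\mathcal M\ra\,d\mu\to0 .
\]
The limit $(g_\infty,V_\infty)$ satisfies $Dp=\mathcal M$ on $\{V_\infty\ge\rho/2\}$.
\end{proposition}

\begin{proof}
It suffices to treat $h$ vanishing near $\partial N$. Indeed, that case gives $Dp=\mathcal M$ in the limit on the collar, which removes the restriction. It also gives the last assertion, as $\rho$ can be increased. By approximation we may take $h$ smooth and compactly supported in the good set.

Decompose $h$ into tame pieces: a multiple of $g$, symmetric products $Z_j\odot e_j$, and a trace-free tensor $h_0$ on the $2$-plane. The first piece contributes nothing, since $\tr Dp=\tr\mathcal M=n$. For the second we use
\[
 (Dp-\mathcal M)(Z,e_j)=Z\la e_j,p\ra+\la Z,p\ra\la e_j,p\ra-\la De_j(Z),p\ra ,
\]
whose integral tends to zero after integrating the first term by parts. By \eqref{eq:adj}, it remains to show that
\begin{equation}\label{eq:goal}
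 \int_N\la\Div h_0,p\ra\,d\mu\to0 .
\end{equation}

We will deform $g$ in the direction of $h_0$, after damping $h_0$ where its gradient concentrates. Write $B_j=De_j$ and $|B|=\sum|B_j|$. Let $\Lambda_0\ge0$ be smooth, bounded in $L^2(N,\mu)$, and at least $|\nabla h_0|+|p|+|B|$ on the support of $h_0$. Solve
\[
 \Div_V\nabla\psi=s\Lambda_0^2\psi+\psi-1
\]
on $N$ with Neumann boundary condition. Then $0\le\psi\le1$. Put $\Lambda=\psi\Lambda_0+|\nabla\psi|$. Testing against $1-\psi$ and against $\psi\varphi^2$ gives
\begin{equation}\label{eq:form}
 \|1-\psi\|^2\le Cs,\qquad\int_N\Lambda^2d\mu\le C,\qquad\int_N\Lambda^2\varphi^2d\mu\le Cs^{-1}\|\varphi\|^2,
\end{equation}
where $\|\cdot\|$ is the norm of $H^1(N,\mu)$. For the rest of the proof let $h=\psi^2h_0$.

Differentiate $\nabla e_j=B_j-\la e_j,\cdot\,\ra p$. For $Z$ orthogonal to $e_j$ this gives
\[
 R(Z,e_j)e_j=-Dp(Z)+\la B_je_j,Z\ra p+(\nabla_ZB_j)e_j-(\nabla_{e_j}B_j)Z .
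\]
The sectional curvature of the $2$-plane does not contribute to $\la\Ric,h\ra$, because $h$ is trace-free on that plane. Summing over $j$, using \eqref{eq:adj}, and moving the derivatives off $B_j$, we obtain
\[
 \la\Ric,h\ra=(n-2)\la\Div h,p\ra+O(|B|\Lambda)+\Div_VO(\Lambda).
\]
Here and below the error terms are supported in the support of $h$. Define a deformation by $\bar g^{-1}=g^{-1}+th$, with $t=\pm s^2$. If $\Gamma$ is the difference of the two connections, then $\bar R=\bar g^{kl}(R_{kl}+\nabla_m\Gamma^m_{kl}-\nabla_k\Gamma^m_{ml})+O(|\Gamma|^2)$. Consequently
\[
 \bar R=R+t\la\Ric,h\ra+\Div\big(-t\Div h+O(t^2|h||\nabla h|)\big)+O(t^2|\nabla h|^2).
\]
Also $\Xi=O(s^2\Lambda)$. Since $\Div=\Div_V-\la p,\cdot\,\ra$, the scalar curvature has the form required in Proposition \ref{prop:energy}, with
\begin{equation}\label{eq:G}
 G=(n-1)t\la\Div h,p\ra+O(s^2|B|\Lambda+s^4\Lambda^2),\qquad|G|\le Cs^2\Lambda^2,\qquad|J|\le Cs^2\Lambda .
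\end{equation}
For the middle bound, note that $|\nabla h|\le C\psi\Lambda$ and $\psi(|p|+|B|)\le\Lambda$. The hypothesis on $\mathcal E$ holds for large $i$ by \eqref{eq:form}. Writing $\phi=1+\varphi$ and using \eqref{eq:form} again, we find
\[
 \delta\ge\|\varphi\|^2+\int_NG\,d\mu-Cs^{3/2}\|\varphi\|-Cs\|\varphi\|^2-Cs^4\ge\int_NG\,d\mu-Cs^3 .
\]
Divide by $s^2$ and use both signs of $t$. As $B\approx0$, \eqref{eq:G} gives $\int\la\Div h,p\ra\,d\mu\to0$. Finally, $\nabla\psi$ and $(1-\psi^2)p$ are null, so \eqref{eq:goal} follows.
\end{proof}

\subsection{The radial direction}

The equation $Dp=\mathcal M$ has the first integral $V^n(1-|p|^2)$, whose value is fixed by the mass.

\begin{proposition}\label{prop:radial}
There is a circle-valued function $\xi_\infty$ such that $U_\infty=(V_\infty,\xi_\infty,\theta_\infty)$ is an isometry from $(\{V_\infty\ge\rho/2\},g_\infty)$ onto $\{r\ge\rho/2\}\subset M_0$. On $N$ we have
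\begin{equation}\label{eq:P}
 |p|^2-(1-V^{-n})\to0\ \text{ in measure},\qquad\lim_{t\downarrow0}\limsup_{i\to\infty}\mu(v\le t)=0 .
\end{equation}
\end{proposition}

\begin{proof}
We first work in the limit on the end. There $Dp=\mathcal M$ and $\Pi p=p$, so $\nabla|p|^2=n(1-|p|^2)p$. Thus $P=V^n(1-|p|^2)$ is constant. Along $T_\tau$, the formula $\Delta V=\nabla^2V(\nu,\nu)+H\nu(V)+\Delta_{T_\tau}V$ and \eqref{eq:M} give
\[
 (n-1-H)\,\nu(V)=\Delta_{T_\tau}V-\tfrac12PV^{1-n}+O(\tau^{1-2n}).
\]
Hence $m(g_\infty)=-P|T|$. By Lemma \ref{lem:end}, $P=1$, that is, $|\nabla V|=\alpha(V)$.

The level sets of $V$ are therefore equidistant. By \eqref{eq:M}, their principal curvatures are $\alpha/V$ along the $e_j$ and $\alpha'(V)$ along the remaining unit direction $e$. Integrating along the normal geodesics gives
\[
 g_\infty=\alpha^{-2}dV^2+\alpha^2\vartheta^2+V^2|d\theta_\infty|^2,
\]
where $\vartheta=e^\flat/\alpha$ is invariant under the normal flow. The equations $De_j=0$ and $Dp=\mathcal M$ imply that $[e,e_j]$ and $[e_j,e_k]$ are orthogonal to $e$, so $\vartheta$ is closed. With the right choice of sign it is asymptotic to $d\xi$, and so has the same periods. Write $\vartheta=d\xi_\infty$. Then $U_\infty$ is a proper local isometry of degree one, hence an isometry.

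Now put $\tilde P=V^n(1-|Y|^2)$ on $N$. Let $\zeta\ge0$ be smooth, constant outside a compact set, and zero only at $1$. Then $\varphi=\chi\zeta(\tilde P)$ is tame and null on the collar. We have
\[
 Y(\tilde P)=V^n\Big(\big(n-(n-2)|Y|^2\big)\la Y,p\ra-2DY(Y,Y)\Big).
\]
Since $Y\approx p$ and $\la e_j,p\ra\approx0$, it follows that
\[
 \int_N\eta\la\nabla\varphi,p\ra\,d\mu=-2\int_N\la h,DY-\mathcal M\ra\,d\mu+o(1),\qquad h=\eta\chi\zeta'(\tilde P)V^n\,Y\otimes Y .
\]
The tensor $h$ is tame and null on the collar. By \eqref{eq:adj} we may replace $DY$ by $Dp$ at a cost $o(1)$, and then the right side tends to zero by Proposition \ref{prop:static}. The transport identity gives $\tilde P\to1$ in measure, which is the first part of \eqref{eq:P}.

For $t>0$, \eqref{eq:flux} and Corollary \ref{cor:Y} now give
\[
 nt\,\mu(v\le t)\le\int_{\{t<v<2t\}}|p|^2d\mu\le2nt\,\mu(t<v<2t)+o(1).
\]
Thus $\mu(v\le t)\le\frac23\mu(v\le2t)+o(1)$, and the second part follows by iteration.
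\end{proof}

Two consequences will be used below. First, $p\,1_{\{|p|>2\}}$ is null. Second, $\int_{\{\eps<V<3/4\}}(1+|p|^2)\,d\mu\to0$. We may therefore shrink the good set so that it lies in $\{V>\frac12\}$.

\section{The conformal coordinate}\label{sec:z}

It remains to construct coordinates on the $\R^2$ factor. Let $\Gamma$ solve $\alpha^2\Gamma'=n\Gamma$ with $\Gamma(\rho)=1$. This function extends smoothly to $(0,\infty)$, with a simple zero at $1$. In terms of $z=\sqrt{\Gamma(r)}\,e^{\mathrm in\xi/2}$, the geon is
\begin{equation}\label{eq:disc}
 M_0=\{|z|^2<\Gamma(\infty)\}\times T',\qquad g_0=\frac{4\alpha^2}{n^2\Gamma}|dz|^2+r^2|d\theta|^2 .
\end{equation}
On $N$ define
\[
 \Delta'f=V^{n-2}\Div(V^{2-n}\nabla f),\qquad d\sigma=V^{2-n}\dvol ,
\]
and let $z$ solve $\Delta'z=0$ with $z=e^{\mathrm in\xi_\infty/2}$ on $\partial N$. Say that a sequence of functions $f$ is \emph{controlled} if $f$, $\Delta'f$ and $\int_N|df|^2d\sigma$ are bounded, and $f$ is bounded in $C^2$ on the collar. The maximum principle, the Dirichlet principle and Schauder estimates show that $z$ is controlled.

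\begin{lemma}[Rellich identity]\label{lem:rellich}
Let $f$ be real and controlled, with $\Delta'f=0$. Then
\begin{equation}\label{eq:R1}
 \int_{\partial N}\nu(f)^2\,dA\le\int_{\partial N}|\nabla_{\partial N}f|^2dA+o(1).
\end{equation}
If moreover $e_j(f)\approx0$ for all $j$, then every controlled $w$ vanishing on $\partial N$ satisfies
\begin{equation}\label{eq:R2}
 \int_N\chi\,\Delta'w\,\la\nabla V,\nabla f\ra\,d\sigma=\int_{\partial N}V^{2-n}\nu(w)\la\nabla V,\nabla f\ra\,dA+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be any real controlled sequence. Extend $f$ and $w$ past $\partial N$ with bounded $C^2$ norm, and multiply them by $\eta$ with $\eps=\frac14$. Since $\Div_V(V\nabla f)=V\Delta'f+nV\la p,\nabla f\ra$, the two consequences of Proposition \ref{prop:radial} show that Lemma \ref{lem:reg} applies. Let $\tilde f,\tilde w$ be the resulting functions, and set
\[
 \mathbf Z=(V\nabla\tilde f,V\nabla\tilde w),\qquad\lambda=\chi\kappa_L(|\mathbf Z|),\qquad
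 \mathcal T=d\tilde f\otimes d\tilde w+d\tilde w\otimes d\tilde f-\la d\tilde f,d\tilde w\ra g .
\]
A direct computation gives
\[
 V^{n-2}\Div\big(V^{2-n}\mathcal T(\nabla V)\big)=\Delta'\tilde f\,\la\nabla V,\nabla\tilde w\ra+\Delta'\tilde w\,\la\nabla V,\nabla\tilde f\ra+V\Big(\la\mathcal T,Dp\ra+(n-2)|p|^2\la d\tilde f,d\tilde w\ra\Big).
\]
We integrate this against $\lambda\,d\sigma$ and examine each term.

The tensor $\lambda\mathcal T$ is tame, so Proposition \ref{prop:static} lets us replace $Dp$ by $\mathcal M$. The last bracket then becomes $-n(1-|p|^2)\sum_je_j(\tilde f)e_j(\tilde w)$, and by \eqref{eq:P} we may replace $1-|p|^2$ by $V^{-n}$. On $\{\lambda>0\}$, the differences $\Delta'(\tilde f-f)$ and $\Delta'(\tilde w-w)$ are bounded in $L^2$ and tend to zero in $L^1$. As $p$ is the sum of a bounded and a null sequence, they contribute $o(1)$. By \eqref{eq:log}, the term containing $\nabla\lambda$ is at most
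\[
 \frac C{\log L}\int_{\{\chi>0\}}\big(|\mathbf Z||D\mathbf Z|+|\mathbf Z|^2\big)d\mu+o(1)\le\frac C{\log L}+o(1).
\]
Finally, for large $L$ the difference between $\lambda\mathcal T$ and the tensor formed from $f$ and $w$ is tame and null on the collar, so its trace tends to zero. Altogether, up to an error $O(1/\log L)+o(1)$,
\[
 \int_{\partial N}V^{2-n}|\nabla V|\big(2\nu(f)\nu(w)-\la df,dw\ra\big)dA
 =\int_N\lambda\Big(\Delta'w\la\nabla V,\nabla f\ra-nV^{1-n}\sum_je_j(f)e_j(w)\Big)d\sigma .
\]
Letting $L\to\infty$ gives \eqref{eq:R2}, and with $w=f$ it gives \eqref{eq:R1}.
\end{proof}

Let $\mathcal J$ be the rotation by $\pi/2$ of the $2$-plane, extended by zero on the $e_j$. We choose orientations compatibly with $U_\infty$ and \eqref{eq:disc}.

\begin{proposition}\label{prop:z}
The following quantities tend to zero in measure:
\[
 dz\circ\mathcal J-\mathrm i\,dz,\qquad F=\la\nabla V,\nabla z\ra-\tfrac n2z,\qquad|z|^2-\Gamma(V).
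\]
On the collar, $z$ converges in $C^1$ to the $z$-component of $U_\infty$.
\end{proposition}

\begin{proof}
On $\partial N$ we have $|\nabla_{\partial N}z|\to n/(2\alpha(\rho))$, and $|\partial N|\to\rho^{n-2}\alpha(\rho)|T|$. By \eqref{eq:R1} and Cauchy--Schwarz,
\begin{equation}\label{eq:Eup}
 \int_N|dz|^2d\sigma=\rho^{2-n}\int_{\partial N}\operatorname{Re}\big(\bar z\,\nu(z)\big)dA\le\tfrac n2|T|+o(1)=2\pi|T'|+o(1).
\end{equation}
Let $\omega=V^{2-n}e_1^\flat\wedge\dots\wedge e_{n-2}^\flat$. Since $De_j\approx0$, we have $d(e_j^\flat/V)\approx0$, so $d(\chi\omega)$ is null. Writing $z=z^1+\mathrm iz^2$, Stokes' theorem gives $\int_N\chi\,dz^1\wedge dz^2\wedge\omega\to\pi|T'|$. For a unit vector $e$ in the $2$-plane,
\[
 |dz|^2d\sigma-2\,dz^1\wedge dz^2\wedge\omega=\Big(|dz(\mathcal Je)-\mathrm i\,dz(e)|^2+\sum_j|dz(e_j)|^2\Big)d\sigma .
\]
Comparing with \eqref{eq:Eup}, we obtain $dz\circ\mathcal J\approx\mathrm i\,dz$ after shrinking the good set. We also see that \eqref{eq:Eup} is asymptotically an equality. This forces $\nu(z)-nz/(2\alpha)\to0$, that is $F\to0$, in $L^2(\partial N)$.

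To propagate this inward, fix $c>0$, take $\eta$ with $\eps=\frac14$, and solve
\[
 \Delta'w=cw+\eta F/\sqrt{1+|F|^2},\qquad w|_{\partial N}=0 .
\]
Then $w$ is controlled, with $|cw|\le1$ and $\int_N|d(cw)|^2d\sigma\le Cc$. The transport identity gives $\int\eta|cw|\,d\mu\le C\sqrt c$. Subtracting Green's formula for $\frac n2z$ and $\bar w$, weighted by $\chi$, from \eqref{eq:R2} yields
\[
 \int_N\chi\,\overline{\Delta'w}\,F\,d\sigma=\int_{\partial N}V^{2-n}\,\overline{\nu(w)}\,F\,dA+o(1)=o(1).
\]
On the good set, $F$ is bounded in $L^2$ up to a term tending to zero in $L^1$. Therefore
\[
 \int_N\frac{\chi|F|^2}{\sqrt{1+|F|^2}}\,d\sigma\le\int_N\chi|cw||F|\,d\sigma+o(1)\le Cc^{1/4}+o(1).
\]
Since $c$ is arbitrary, $F\to0$ in measure, and hence in each $L^1(N_\eps)$.

Now let $\varphi=\big||z|^2-\Gamma(V)\big|$, which vanishes on $\partial N$. By what was just proved and \eqref{eq:P}, $\la\nabla V,\nabla\varphi\ra-n\varphi\to0$ in $L^1(N_\eps)$. The right side of \eqref{eq:T} is thus at most $o(1)$, so $\varphi\to0$ in measure. Lastly, any $C^1$ limit of $z$ on the collar solves the ordinary differential equation $F=0$ along the radial geodesics with the given boundary values. This identifies the limit.
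\end{proof}

\section{Area estimate via the defect}\label{sec:area}

We now assemble the coordinates and cut along a level set of their defect from being an isometry. Selecting a level set of small area and then counting preimages is the method of \cite{DS25}, also used in \cite{ABKK25,Ng26}. Our defect is an oriented version of the singular-value defect of \cite{Ng26}.

Let $\tilde z$ be the regularization of $z$ from the proof of Lemma \ref{lem:rellich}. Using \eqref{eq:disc}, define $U:M\to\mathbb C\times T'$ to be $(\tilde z,\tilde\theta)$ on $\{V\le\rho/2\}$ and $U_\infty$ on $\{V\ge2\rho/3\}$. In between, take a convex combination with a fixed smooth function of $V$ as weight; this makes sense because $\tilde\theta-\theta_\infty$ is single-valued. Where $U$ takes values in $M_0$, define the \emph{defect} $\Phi$ to be the distance from $dU$ to the orientation-preserving linear isometries.

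\begin{theorem}\label{thm:area}
There are open sets $\mathcal O\subset M$ with bounded complement, on which $U$ is a diffeomorphism onto an open set $O\subset M_0$, such that
\[
 \sup_{\mathcal O}\Phi\to0,\qquad\mu(M\setminus\mathcal O)\to0,\qquad\Vol(M_0\setminus O)\to0 .
\]
The boundary of $O$ lies in a closed immersed hypersurface $\Sigma$ whose area tends to zero. Both $\Sigma$ and $M_0\setminus O$ lie in a fixed compact set.
\end{theorem}

\begin{proof}
By the uniform decay \eqref{eq:ALH}, $g\to g_\infty$ uniformly on the whole end. Hence $\Phi\to0$ uniformly on $\{V\ge2\rho/3\}$.

We claim that $\Phi\to0$ in measure on $N$. By \eqref{eq:P} we may restrict to $\{v\ge t\}$ with $t>0$, where $e=\Pi p/|\Pi p|$ is defined outside a set of measure $o(1)$. Propositions \ref{prop:frame}, \ref{prop:radial} and \ref{prop:z} show that, up to errors tending to zero in measure,
\[
 |\tilde z|^2=\Gamma(V),\qquad d\tilde z(e)=\frac{n\tilde z}{2\alpha},\qquad d\tilde z(\mathcal Je)=\frac{\mathrm in\tilde z}{2\alpha},\qquad d\tilde z(e_j)=0,\qquad Vd\tilde\theta^j=e_j^\flat .
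\]
In view of \eqref{eq:disc}, these relations describe an orientation-preserving isometry. On the collar the two maps being interpolated, and their differentials, differ by $o(1)$ in measure. This proves the claim.

Choose $1<c<\sqrt{\Gamma(\infty)}$ and a Lipschitz function $0\le\psi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[c,\infty)$. Put $\lambda=\chi\,\kappa_L(|V\nabla\tilde z|)\,\psi(|\tilde z|)$. For a fixed large $L$ we have $\lambda\to1$ in measure. On $\{\lambda>0\}$ the map $U$ takes values in a fixed compact subset of $M_0$, its differential is bounded, and $\nabla dU$ is bounded in $L^2$. Let $0\le\psi_1(V)\le1$ be Lipschitz, equal to $1$ for $V\le2\rho/3$ and to $0$ for $V\ge\rho$. For small $\beta>0$, the function
\[
 \Psi=\psi_1\cdot\big(1-\lambda\,(1-\Phi/\beta)_+\big)
\]
is then tame and null, and it equals $1$ on $\{V\le\frac12\}$. For large $i$ we have $\Phi<\beta$ on $\{\Psi<1\}$. Moreover
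\[
 \int_{\{1/8<\Psi<7/8\}}|\nabla\Psi|\,\dvol\le C_\beta\,\mu(\Psi>\tfrac18)^{1/2}\to0 .
\]
Apply the co-area formula and Sard's theorem to a smooth approximation of $\Psi$, and let $\beta\to0$ slowly. We obtain closed domains $\mathcal G\supset M\setminus N$ with smooth compact boundary such that $|\partial\mathcal G|\to0$, $\mu(M\setminus\mathcal G)\to0$ and $\sup_{\mathcal G}\Phi\to0$.

The restriction $U|_{\mathcal G}$ is a proper, orientation-preserving immersion, which we may take to be smooth after an arbitrarily small perturbation in the strong $C^1$ topology. Let $\Sigma=U(\partial\mathcal G)$, and let $\mathsf n(y)$ be the number of preimages of $y$ in $\mathcal G$. This function is locally constant off $\Sigma$ and equals $1$ outside a fixed compact set. By Stokes' theorem its total variation is at most $2|\partial\mathcal G|$. The Poincar\'e inequality on a fixed compact domain of $M_0$ gives $\int_{M_0}|\mathsf n-1|\to0$. Set
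\[
 O=\{\mathsf n=1\}\setminus\Sigma,\qquad\mathcal O=\mathcal G\cap U^{-1}(O).
\]
By the area formula, $\Vol(M_0\setminus O)$ and $\mu(\mathcal G\setminus\mathcal O)$ are both at most $C\int|\mathsf n-1|$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is enough to show that every subsequence has a further subsequence for which the conclusion holds. Thus we may use Theorem \ref{thm:area}. Lemma \ref{lem:length} provides closed sets $A\subset O$ with bounded complement such that $|\partial A|\to0$, $\Vol(M_0\setminus A)\to0$, and the length metric of $A$ differs from $d_{g_0}$ by $o(1)$ uniformly. Let
\[
 Z=M\setminus(U|_{\mathcal O})^{-1}(A).
\]
Since $\Phi\to0$ uniformly on $\mathcal O$, properties (1) and (2) hold, and $\mu(Z)\to0$.

For (3), note that $U$ distorts the length of curves in $\mathcal O$ by a factor $1+o(1)$. Along the end the distortion is also $1+O(r^{-n})$, uniformly in $i$. The curves that nearly realize distances in either space spend bounded length in a fixed compact set of $M_0$, since they have bounded additive excess and that set has bounded diameter in the length metric. Likewise they spend length $O(k)$ in each region $\{e^k\le r\le e^{k+1}\}$, which has diameter $O(k)$. The total additive distortion is therefore at most $o(1)+C\sum_kk\min\{o(1),e^{-nk}\}$, which tends to zero. This proves (3). Properties (2) and (3) give pointed measured Gromov--Hausdorff convergence.
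\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fill}]
Choose $\beta=\beta_i\downarrow0$ with $H\ge H_*-\beta$ on $\partial\Omega$. After scaling by $1+\beta$, the fill-in has $R>-n(n-1)$ and $H\ge H_*-C\beta$. We attach to it a small perturbation of the exterior of the geon.

Write $g_0=dt^2+\gamma_t$ on $\{r\ge r_*\}=\{t\ge0\}$, and let $\psi(t)\ge0$ be compactly supported and equal to $1$ near $0$. Let $R_1$ and $H_1$ be the scalar curvature of $dt^2+(1+\beta\psi)^2\gamma_t$ and the mean curvature of its level sets. By \eqref{eq:fol}, the metric
\[
 g^+=w(t)^{-1}dt^2+(1+\beta\psi)^2\gamma_t
\]
has scalar curvature $wR_1-H_1w'$. Solve the linear equation $wR_1-H_1w'=-n(n-1)+\beta\psi$ with $w(0)=1-C'\beta$, where $C'$ is a large fixed constant. Outside the support of $\psi$ the equation reads $H_1w'=-n(n-1)(w-1)$, so $w=1+O_4(\beta r^{-n})$. Thus $g^+$ satisfies \eqref{eq:ALH} uniformly and has mass $-|T|+O(\beta)$.

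The two metrics agree on the common boundary. The inner mean curvature is strictly larger than the outer one, and $R>-n(n-1)$ on both sides near the corner. By \cite[Theorem 5]{BMN11}, the corner can be smoothed by an arbitrarily $C^0$-small change in a thin neighborhood, preserving this inequality. The resulting manifolds satisfy the hypotheses of Theorem \ref{thm:main}. Restrict $Z$ and $U$ to $\Omega$.

It remains to locate the image. On $\{r>r_*\}$ the metrics converge to $g_0$, and the potentials subconverge to a solution $V_\infty$ of $\Delta V=nV$. The isometry $U_\infty$ preserves $r$, because $|\Ric+(n-1)g_0|$ is a nonzero multiple of $r^{-n}$. So $V_\infty=r$ near infinity, and hence on all of $\{r>r_*\}$ by unique continuation. Take $\rho>r_*$. Since $r\circ U-V\to0$ in measure and $\mu(Z)\to0$, the almost isometric embedding $U$ maps the attached annulus $\{r_*<r<\rho\}$ into the same annulus of $M_0$, up to volume $o(1)$. By comparing volumes, it maps onto that annulus up to volume $o(1)$. As $U$ is injective and its image misses only volume $o(1)$, the image of $\Omega\setminus Z$ differs from $\Omega_0$ by volume $o(1)$.
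\end{proof}

\appendix

\section{Existence of the graphs}\label{app:graphs}

\begin{proof}[Proof of Lemma \ref{lem:graphs}]
We solve \eqref{eq:graph} on $M_{\tau'}$ with $w=0$ on the boundary, and let $\tau'\to\infty$. By the Leray--Schauder theorem and standard regularity theory \cite[Chapters 11 and 13]{GT01}, it suffices to prove height and gradient estimates. Those below remain valid when $(a,H_0)$ is multiplied by a parameter in $[0,1]$.

\emph{Barriers.} We use barriers with a vertical tangent, as in \cite{SY81}. Put $x=1/r$, and define $B$ on $[0,x_1]$ by
\[
 B(0)=0,\qquad\frac{B'}{\sqrt{1+|a|^2+B'^2}}=\varsigma:=(x/x_1)^q .
\]
Then $B=O(x^{q+1})$ and $B'(x_1)=\infty$. In the hyperbolic metric $b+r^2dt^2$, the graph of $a\cdot\theta+B$ has mean curvature $x\varsigma'-n\varsigma=-\varsigma/4$, and its second fundamental form is bounded independently of $x_1$. Passing to $g+V^2dt^2$ changes the mean curvature $\Div_VX$ by $O(x^n)$. So for small $x_1$ this graph is a strict supersolution, and the graph of $a\cdot\theta-B$ is a strict subsolution. The maximum of $w-B$ over $\{1/\tau'\le x\le x_1\}$ cannot be interior, and it cannot occur at $x_1$ because of the infinite slope. Hence $|w|\le B(x)-B(1/\tau')$ there. This gives the decay of $w$ and a boundary gradient estimate.

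\emph{Height.} For large $k$, the set $\{w>k\}$ lies in a fixed compact region and $H_0\ge0$ on it. In this step constants may depend on $M$, but not on $\tau'$. Testing against $(w-k)_+$ and using $\la X,\nabla w\ra\ge|\nabla w|-C$, we get $\int_{\{w>k\}}|\nabla w|\le C\Vol(w>k)$. The Sobolev inequality gives $\int(w-k)_+\le C\Vol(w>k)^{1+1/n}$. Integrating this differential inequality in $k$ bounds $w$ from above. The lower bound is symmetric.

\emph{Gradient.} Regard the graph as a hypersurface in the product metric $V^{-2}g+dt^2$, with upward unit normal $\mathbf n$ and $\Theta=\la\mathbf n,\partial_t\ra=1/W$. Equation \eqref{eq:graph} says that its mean curvature is $\la\mathbf F,\mathbf n\ra$, where $\mathbf F=VH_0\partial_t+n\nabla v$ and the gradient is taken in the product metric. Since $\nabla_{\partial_t}\mathbf F$ is vertical, the Jacobi equation for $\partial_t$ gives
\[
 \Delta\Theta\le C(\Theta+|\nabla\Theta|)
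\]
on the graph. We follow \cite{Kor86}. At an interior maximum of $e^{Lw}/\Theta$ we find $L^2|\nabla w|^2\le C(1+L)$, while $|\nabla w|\ge\frac12$ on the graph wherever $W$ is large. For large $L$ this bounds $W$ on $M_{\tau'}$. The same argument with the localized weight of \cite{Kor86} bounds $W$ at the center of a ball in terms of the oscillation of $u$ on the ball.

On the end, apply the local estimate after rescaling the product metric by $r^2$ at the center. The geometry and the oscillation are then uniformly bounded, and hence so is $W$. Schauder estimates and the barriers give $w=O_4(r^{-q-1})$ with uniform constants.
\end{proof}

\section{The induced length metric}

The following is a version for the geon of the Euclidean excision theorem of \cite{DS25}.

\begin{lemma}\label{lem:length}
Let $O,\Sigma\subset M_0$ be as in Theorem \ref{thm:area}. There are closed sets $A\subset O$, with complements in a fixed compact set, such that $|\partial A|\to0$, $\Vol(M_0\setminus A)\to0$, and the length metric $d_A$ satisfies $\sup|d_A-d_{g_0}|\to0$.
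\end{lemma}

\begin{proof}
Let $\mathcal K$ be a fixed sublevel set of $r$ containing the $3$-neighborhoods of $\Sigma$ and $M_0\setminus O$. It is convex, since $\nabla^2r\ge0$ on $M_0$. For small $t\le1$, depending on $i$, the $2t$-neighborhood of $\Sigma$ has volume at most $5t|\Sigma|$. By the co-area formula there is $t'\in(t/2,t)$ such that the closed set $A'=\{y\in O:d(y,\Sigma)\ge t'\}$ has $|\partial A'|\le10|\Sigma|$.

A geodesic that starts in $O$ outside the $2t$-neighborhood and leaves $A'$ spends length at least $t$ in that neighborhood. The segment inequality \cite[Theorem 2.11]{CC96} states that $\int_{\mathcal K\times\mathcal K}\int_{\gamma_{xy}}\varphi\le C\int\varphi$ for $\varphi\ge0$, where $\gamma_{xy}$ is a minimizing geodesic. Apply it to the indicator function of the neighborhood. We find that the pairs $(x,y)$ with $\gamma_{xy}\not\subset A'$ have measure $o(1)$. Hence there are $\beta\to0$ and a compact set $B\subset\mathcal K\cap A'$ with $\Vol(\mathcal K\setminus B)\le\beta$, each point of which is joined in $A'$ by minimizing geodesics to all of $\mathcal K$ except for volume $\beta$.

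Let $\varsigma=C\beta^{1/n}$ be such that balls of radius $\varsigma$ in $\mathcal K$ have volume greater than $2\beta$. Then $B$ is $\varsigma$-dense in $\mathcal K$. Any $x,x'\in B$ are joined in the above way to a common point within $\varsigma$ of $x$, so $d_{A'}(x,x')\le d_{g_0}(x,x')+2\varsigma$.

Let $f$ be the $d_{A'}$-distance from $B\cup\overline{M_0\setminus\mathcal K}$. It is lower semicontinuous, and locally $1$-Lipschitz in the interior of $A'$ wherever it is finite. The set $\{f>0\}$ has volume at most $\beta$. So some level $\tau\in[3\sqrt\varsigma,4\sqrt\varsigma]$ has area at most $\beta/\sqrt\varsigma=o(1)$ in the interior of $A'$. Put $A=\{f\le\tau\}$. The claims on area and volume follow.

The set $A$ contains every path in $A'$ of length at most $3\sqrt\varsigma$ that starts in $B$. Given two points of $B$, divide a geodesic between them into $O(\varsigma^{-1/2})$ steps of length at most $\sqrt\varsigma$, and move the division points into $B$. This shows that $d_A\le d_{g_0}+C\sqrt\varsigma$ on $B$. Every point of $A\cap\mathcal K$ lies within $d_A$-distance $C\sqrt\varsigma$ of $B$, so the same bound holds on $A\cap\mathcal K$. For arbitrary points of $A$, follow a minimizing geodesic of $M_0$ and replace its part in $\mathcal K$ by one of these paths.
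\end{proof}

\begin{thebibliography}{ABKK25}

\bibitem[AL25]{AL25} A. Alaee and J. Liu, \emph{Stability of positive mass theorem for static quasi-local energy of compact (locally) hyperbolic graphical manifolds}, arXiv:2503.16246.

\bibitem[ABKK25]{ABKK25} B. Allen, E. Bryden, D. Kazaras and M. Khuri, \emph{Proof of the Penrose conjecture with suboptimal constant}, preprint, 2025.

\bibitem[B\"aH23]{B\"aH23} C. B\"ar and B. Hanke, \emph{Boundary conditions for scalar curvature}, in Perspectives in Scalar Curvature, Vol. 2, World Scientific, 2023; arXiv:2012.09127.

\bibitem[BCH+20]{BCH+20} H. Barzegar, P. T. Chru\'sciel, M. H\"orzinger, M. Maliborski and L. Nguyen, \emph{Remarks on the energy of asymptotically Horowitz--Myers metrics}, Phys. Rev. D 101 (2020).

\bibitem[BK10]{BK10} H. Bray and M. Khuri, \emph{A Jang equation approach to the Penrose inequality}, Discrete Contin. Dyn. Syst. 27 (2010).

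\bibitem[BH24]{BH24} S. Brendle and P.-K. Hung, \emph{Systolic inequalities and the Horowitz--Myers conjecture}, Acta Math., to appear; arXiv:2406.04283.

\bibitem[BH25]{BH25} S. Brendle and P.-K. Hung, \emph{The rigidity statement in the Horowitz--Myers conjecture}, arXiv:2504.16812.

\bibitem[BMN11]{BMN11} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).

\bibitem[CGP23]{CGP23} A. J. Cabrera Pacheco, M. Graf and R. Perales, \emph{Intrinsic flat stability of the positive mass theorem for asymptotically hyperbolic graphical manifolds}, arXiv:2304.08443.

\bibitem[CC96]{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CM99]{CM99} N. R. Constable and R. C. Myers, \emph{Spin-two glueballs, positive energy theorems and the AdS/CFT correspondence}, J. High Energy Phys. (1999).

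\bibitem[DGS14]{DGS14} M. Dahl, R. Gicquaud and A. Sakovich, \emph{Asymptotically hyperbolic manifolds with small mass}, Comm. Math. Phys. 325 (2014).

\bibitem[DS25]{DS25} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. 239 (2025).

\bibitem[GSW03]{GSW03} G. J. Galloway, S. Surya and E. Woolgar, \emph{On the geometry and mass of static, asymptotically AdS spacetimes, and the uniqueness of the AdS soliton}, Comm. Math. Phys. 241 (2003).

\bibitem[GT01]{GT01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem[HM98]{HM98} G. T. Horowitz and R. C. Myers, \emph{The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D 59 (1998).

\bibitem[HI01]{HI01} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001).

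\bibitem[Kor86]{Kor86} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2 (1986).

\bibitem[LX19]{LX19} J. Li and C. Xia, \emph{An integral formula and its applications on sub-static manifolds}, J. Differential Geom. 113 (2019).

\bibitem[Ng26]{Ng26} E. Ng, \emph{The suboptimal Penrose inequality for charged initial data sets}, arXiv preprint, 2026.

\bibitem[SS17]{SS17} A. Sakovich and C. Sormani, \emph{Almost rigidity of the positive mass theorem for asymptotically hyperbolic manifolds with spherical symmetry}, Gen. Relativity Gravitation 49 (2017).

\bibitem[SY81]{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. 79 (1981).

\bibitem[WZ26]{WZ26} G. Wang and Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

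\bibitem[Wan24]{Wan24} Y. Wang, \emph{Fill-ins of tori with scalar curvature bounded from below}, arXiv:2411.14667.

\bibitem[Woo17]{Woo17} E. Woolgar, \emph{The rigid Horowitz--Myers conjecture}, J. High Energy Phys. (2017); arXiv:1602.06197.

\end{thebibliography}

\end{document}
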